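\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newenvironment{named}[1]{\begin{trivlist}\item[]{\bf #1}\itshape}{\end{trivlist}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\scal}{\operatorname{scal}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\begin{document}

\title{Almost parallel spinors: Ricci flow and limit spaces}
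\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider compact spin manifolds with Ricci curvature bounded below, almost non-negative scalar curvature and a small Dirac eigenvalue. We show that their non-collapsed Gromov--Hausdorff limits are smooth and carry a parallel spinor outside a closed set of codimension four. The proof rests on a monotonicity formula for the spinorial energy along the Ricci flow. As applications, we prove the stability of the torus rigidity theorem under a lower Ricci bound in every dimension, and we answer Lott's question on the $\hat A$-genus of almost non-negatively curved manifolds in the non-collapsed case.
\end{abstract}

\maketitle

\section{Introduction}

Index theory turns weak curvature conditions into strong ones. On a compact spin manifold with non-zero $\hat A$-genus, or more generally non-zero $\alpha$-invariant, a metric of non-negative scalar curvature has a parallel spinor and is therefore Ricci-flat~\cite{hi74}. On a torus such a metric is flat~\cite{gl83}. Gromov~\cite{gr14} raised the question whether rigidity of this kind is stable: must a metric of almost non-negative scalar curvature be close to a rigid one? In the Gromov--Hausdorff sense the answer is negative without further hypotheses, as Lee, Naber and Neumayer showed on tori~\cite{lnn23}. A natural hypothesis is a lower Ricci bound, for it guarantees that limit spaces exist. Under hypotheses of this type, stability has been proved for three-dimensional tori~\cite{abk22},~\cite{hkmpr24}. For spin $4$-manifolds with non-zero $\hat A$-genus there is the work of Kapovitch and Lott~\cite{kl19}, and small Dirac eigenvalues were studied by Ammann and Sprouse~\cite{as07}. Both assume an upper curvature bound as well. With a two-sided Ricci bound, non-collapsed metrics converge in $C^{1,\alpha}$ outside a set of codimension four~\cite{cn15}, and one can pass to the limit in a spinor equation. With a lower bound alone, the singular points of a limit space can be dense.

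\medskip

In this article we treat the stability problem under a lower Ricci bound in all dimensions $n\geq3$. Let $D_g$ be the Dirac operator of a complete spin manifold $(M,g)$. Our basic hypothesis is
\begin{equation}\tag{$*_\epsilon$}
\scal^g\geq-\epsilon\qquad\text{and}\qquad\inf\spec D_g^2\leq\epsilon.
\end{equation}
The second condition holds for every metric if $M$ is compact and $\alpha(M)\neq0$. By the Lichnerowicz formula, $(*_\epsilon)$ gives a normalised spinor $\phi$ for which
\[
\cE(g,\phi)=\tfrac12\int_M|\nabla^g\phi|^2\,dv^g
\]
is small. It also shows that $\int\scal^g|\phi|^2$ is small. This does not directly control $\int\scal^g$, since curvature might concentrate on a set of small capacity where $\phi$ is small, as it does near a cone point of a surface.

To overcome this we use the idea of Ammann, Wei\ss{} and Witt~\cite{aww16}. They regard $\cE$ as a function of the {\em pair} $(g,\phi)$, compare spinors for different metrics by the Bourguignon--Gauduchon connection~\cite{bg92}, and decrease $\cE$ along a parabolic flow of pairs. Their flow is the gradient flow of $\cE$. We instead move the metric by the Ricci flow, for which pseudolocality is available, and the spinor by the heat equation. Their variation formula for the spinor connection then yields

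\begin{named}{Proposition A (Monotonicity).}
Let $g(t)$ be a Ricci flow on a compact spin manifold, and let $\psi(t)$ solve the spinor heat equation along $g(t)$. Then
\[
\tfrac{d}{dt}\cE(g,\psi)=-\int_M|\cD\nabla\psi|^2\,dv-\tfrac14\int_M\scal\,|\nabla\psi|^2\,dv,
\]
where $\cD$ is the Dirac operator on spinor-valued $1$-forms.
\end{named}

The operator $\cD$ already governs deformations of parallel spinors in~\cite{wa91} and~\cite{dww05}. A monotonicity formula for a weighted spinorial energy, with the spinor determined by an elliptic equation, is due to Baldauf and Ozuch~\cite{bo23}. What matters here is that Proposition~A can be localised, and that the only curvature term in it is the scalar curvature. We can therefore start the flow at metrics whose curvature is uncontrolled. This gives our main result.

\begin{named}{Theorem B (Structure of the limit).}
Let $(M_i^n,g_i)$ be compact spin manifolds with $\Ric\geq-\Lambda$, $\diam\leq1$ and $\vol\geq v>0$ which satisfy $(*_{\epsilon_i})$ with $\epsilon_i\to0$. If they converge to $X$ in the Gromov--Hausdorff sense, then there is a closed set $\cS\subset X$ of Hausdorff dimension at most $n-4$ such that $X\setminus\cS$ is a smooth Ricci-flat manifold with a non-zero parallel spinor.
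\end{named}

The Kummer degeneration of $K3$-surfaces shows that codimension four is optimal. Ricci flow has been used to prove regularity of limit spaces before, notably by Tian and Wang~\cite{tw15}, who assume that the flow exists for a definite time and that its scalar curvature is almost constant in an integral sense. Our exclusion of singularities of low codimension follows the pattern of~\cite{cct02}. If the sectional curvature is bounded below, no singularities occur at all.

\begin{named}{Theorem C (Sectional curvature bounds).}
Let $(M^n,g)$ be a compact spin manifold with $\diam\leq1$ and $\vol\geq v>0$.

\smallskip

\noindent{\rm(i)} There is $\epsilon(n,\Lambda,v)>0$ such that if $\sec\geq-\Lambda$ and $(*_\epsilon)$ holds, then $M$ admits a metric with a non-zero parallel spinor.

\smallskip

\noindent{\rm(ii)} There is $\epsilon(n,v)>0$ such that if $\sec\geq-\epsilon$, then $D_g$ is invertible or $M$ admits a flat metric. In either case $\hat A(M)=0$.
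\end{named}

Lott~\cite{lo00} asked whether an almost non-negatively curved spin manifold has vanishing $\hat A$-genus, and proved this under an upper bound on the sectional curvature. Part (ii) gives an affirmative answer under a lower volume bound instead. It also shows that a homotopy sphere with $\alpha\neq0$ has no non-collapsed sequence of almost non-negatively curved metrics. We do not answer Lott's question in the collapsed case. For aspherical manifolds, however, no volume bound is needed.

\begin{named}{Theorem D (Aspherical manifolds).}
For all $n$, $\Lambda$ and $\tau>0$ there is $\epsilon>0$ with the following property. Let $(M^n,g)$ be compact and aspherical with $\Ric\geq-\Lambda$, $\diam\leq1$ and $\scal\geq-\epsilon$, and assume that the Dirac operator of the universal cover is not invertible. Then $M$ is diffeomorphic to an infranilmanifold, and $(M,g)$ is $\tau$-close in the Gromov--Hausdorff distance to $\R^n/G$ for a closed cocompact group $G$ of isometries. If $M$ is a torus, then $\R^n/G$ is a flat torus of dimension at most $n$.
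\end{named}

The hypothesis on the Dirac operator holds for every metric if $M$ admits a metric of non-positive sectional curvature~\cite{gl83}, or if $M$ is spin and $\pi_1(M)$ satisfies the strong Novikov conjecture for the reduced $C^*$-algebra~\cite{ro83}. Thus Theorem~D proves the stability of the torus rigidity theorem under a lower Ricci bound in every dimension, with collapsing allowed. It should be compared with the theorem of Kapovitch and Wilking~\cite{kw11} that aspherical manifolds of almost non-negative {\em Ricci} curvature are infranil. In Theorem~D the Ricci bound is arbitrary, and only the scalar curvature is almost non-negative.

\section{Spinors and limit spaces}

In this section we fix notation and state the facts on limit spaces which we need. For spin geometry we refer to~\cite{lm89}.

\subsection{Spinors}

Riemannian manifolds are connected and of dimension $n\geq3$ unless otherwise stated. We put $\Delta=-\nabla^*\nabla$ and $R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$. In a local orthonormal frame, $R_{ijkl}=g(R(e_i,e_j)e_k,e_l)$, and repeated indices are summed. The curvature of the spinor bundle $\Sigma_gM$ is $R^\Sigma_{ij}=\frac14R_{ijab}\,e_a\cdot e_b$, and
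\begin{equation}\label{ricid}
e_a\cdot R^\Sigma(X,e_a)\psi=-\tfrac12\Ric(X)\cdot\psi.
\end{equation}
We write $\Psi_k=\Psi(e_k)$ for a section $\Psi$ of $T^*M\otimes\Sigma_gM$. The Weitzenb\"ock formulae for $D_g$ and for $\cD=e_a\cdot\nabla_a$ read
\begin{equation}\label{weitz}
D_g^2=-\Delta+\tfrac14\scal,\qquad
(\cD^2\Psi)_k=-(\Delta\Psi)_k+\tfrac14\scal\,\Psi_k-2R^\Sigma_{ki}\Psi_i.
\end{equation}
Indeed, the twisting term in $\cD^2$ is $-\frac12R_{abki}\,e_a\cdot e_b\cdot\Psi_i$, which equals $-2R^\Sigma_{ki}\Psi_i$ by pair symmetry.

Along a path of metrics $g(t)$, the Bourguignon--Gauduchon connection defines a metric covariant derivative $\nabla_t$ on tensors and spinors. On vector fields it is $\nabla_tX=\partial_tX+\frac12\dot g(X)$. If $X$ does not depend on $t$, then by~\cite[Section 4.3]{aww16}
\begin{equation}\label{variation}
\nabla_t(\nabla_X\psi)=\nabla_X(\nabla_t\psi)+\tfrac14\sum_{a\neq b}(\nabla_a\dot g)(X,e_b)\,e_a\cdot e_b\cdot\psi.
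\end{equation}
Since the heat equation does not preserve unit length, we work with spinors satisfying $|\psi|\leq1$ and with the energy density
\[
e(\psi)=|\nabla\psi|^2+(1-|\psi|^2)^2.
\]

\subsection{Limit spaces}\label{limits}

Let $(M_i,g_i,p_i)$ be complete with $\Ric\geq-\Lambda$ and $\vol B(p_i,1)\geq v>0$, and let $(X,d,p)$ be a pointed Gromov--Hausdorff limit. We call $X$ a {\em non-collapsed limit}, and we realise the convergence inside a proper metric space. Let $\omega_n$ be the volume of the Euclidean unit ball. The following results are due to Colding~\cite{co97} and Cheeger--Colding~\cite{cc97}.

\smallskip

\noindent(L1) The measures $dv^{g_i}$ converge weakly to the Hausdorff measure $\cH^n$, volumes of balls converge, and the Bishop and Bishop--Gromov inequalities hold on $X$. In particular, the density $\theta(x)=\lim_{r\to0}\cH^n(B(x,r))/\omega_nr^n$ is lower semi-continuous and at most $1$.

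\smallskip

\noindent(L2) Every tangent cone is a metric cone. We have $\theta(x)=1$ if and only if one, and then every, tangent cone at $x$ is $\R^n$. These points form the regular set $\cR$, and $\cS=X\setminus\cR$.

\smallskip

\noindent(L3) The set of points at which no tangent cone splits off $\R^{k+1}$ has Hausdorff dimension at most $k$. A non-collapsed limit of the form $\R^{n-1}\times C(Y)$ is $\R^n$.

\section{The spinorial energy along the Ricci flow}

In this section we prove Proposition~A and derive a local version of it.

\subsection{Monotonicity}

\begin{prop}\label{evolution}
Let $\dot g=-2\Ric$ and $\nabla_t\psi=\Delta\psi$. Then $\Psi=\nabla\psi$ satisfies
\begin{equation}\label{evol}
\nabla_t\Psi=-\cD^2\Psi+\tfrac14\scal\,\Psi.
\end{equation}
\end{prop}

\begin{proof}
Put $S_k=-\frac12\sum_{a\neq b}\nabla_a\Ric_{bk}\,e_a\cdot e_b\cdot\psi$. We have $\nabla_tX=-\Ric(X)$ for a vector field $X$ independent of $t$. Hence~\eqref{variation} gives
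\[
(\nabla_t\Psi)_k=\nabla_k\Delta\psi+S_k+\Psi(\Ric e_k).
\]
On the other hand, commuting covariant derivatives twice yields
\[
(\Delta\Psi)_k=\nabla_k\Delta\psi+(\nabla_iR^\Sigma)_{ik}\psi+2R^\Sigma_{ik}\Psi_i+\Psi(\Ric e_k).
\]
The contracted Bianchi identity $\nabla_iR_{ikab}=\nabla_b\Ric_{ak}-\nabla_a\Ric_{bk}$ shows that $(\nabla_iR^\Sigma)_{ik}\psi=S_k$. Therefore $(\nabla_t\Psi)_k=(\Delta\Psi)_k+2R^\Sigma_{ki}\Psi_i$, which is~\eqref{evol} by~\eqref{weitz}.
\end{proof}

Since $\partial_t\,dv=-\scal\,dv$, pairing~\eqref{evol} with $\Psi$ and integrating proves Proposition~A.

\subsection{Controlled flows}

We write $d_t$, $B_t$ and $\vol_t$ for the distance, the balls and the volume of $g(t)$.

\begin{defn}
A Ricci flow $g(t)$, $t\in[0,T]$, $T\leq1$, is {\em controlled} with constants $\kappa,c>0$ if it is complete with bounded curvature and if, for all $x$ and $t>0$,
\[
\scal\geq-\kappa,\qquad|\Rm|\leq2/t,\qquad\vol_tB_t(x,\sqrt t)\geq c\,t^{n/2}.
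\]
\end{defn}

A controlled flow satisfies $dv^{g(t)}\leq e^{\kappa t}dv^{g(0)}$. By Shi's estimates~\cite{sh89} and the volume bound, the metric $t^{-1}g(t)$ has uniformly bounded geometry of all orders. Moreover, by~\cite[Lemma 8.3]{pe02} there is $\beta=\beta(n)$ such that
\begin{equation}\label{dist1}
t\mapsto d_t(x,z)+\beta\sqrt t\quad\text{is non-decreasing.}
\end{equation}
A lower Ricci bound at time zero gives an estimate in the other direction. This is a standard covering argument, compare~\cite{hkrx20}.

\begin{lem}\label{distlem}
Let $g(t)$ be controlled, $r\leq1$ and $\Ric^{g(0)}\geq-\Lambda$ on $B_0(x,2r)$. There is $C_0=C_0(n,\Lambda,\kappa,c)$ such that for $z\in B_0(x,r)$ and $(2+\beta)\sqrt t\leq r$
\[
d_t(x,z)\leq C_0\bigl(d_0(x,z)+\sqrt t\bigr).
\]
\end{lem}

\begin{proof}
Cut a minimising $g(0)$-geodesic from $x$ to $z$ into at most $1+d_0(x,z)/\sqrt t$ pieces of length at most $\sqrt t$. On one piece choose a maximal family of points $z_1,\ldots,z_m$ with mutual $d_t$-distance at least $2\sqrt t$. The balls $B_t(z_l,\sqrt t)$ are disjoint, and by~\eqref{dist1} they lie in $B_0(z_1,(2+\beta)\sqrt t)$. Bishop's inequality at time zero gives $mc\,t^{n/2}\leq Ct^{n/2}$, so $m$ is bounded. The piece is connected and covered by the balls $B_t(z_l,2\sqrt t)$. Hence its $d_t$-diameter is at most $4m\sqrt t$.
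\end{proof}

\subsection{Localisation}

Let $g(t)$ be a controlled flow on a spin manifold, and let $\psi(0)$ be a smooth spinor of compact support with $|\psi(0)|\leq1$. Every solution of $\nabla_t\psi=\Delta\psi$ satisfies
\begin{equation}\label{length}
(\partial_t-\Delta)|\psi|^2=-2|\nabla\psi|^2.
\end{equation}
Solving Dirichlet problems on an exhaustion, we therefore obtain a smooth solution on $[0,T]$ with $|\psi|\leq1$. Interior parabolic estimates for the rescaled flow give
\begin{equation}\label{bern}
|\nabla^k\psi|\leq C_kt^{-k/2}.
\end{equation}
Fix a point $x$ and $0<r\leq1$, assume $\vol_0B_0(x,r)\leq V$, and put
\[
\eta=\int_{B_0(x,r)}e(\psi(0))\,dv^{g(0)},\qquad
A_s(t)=\{z: d_t(x,z)+\beta\sqrt t<s\}.
\]
In the rest of this section, constants may depend on $n$, $\kappa$, $c$, $r$, $V$ and the indices shown.

\begin{prop}\label{decay}
For every $j\geq1$ there is $C_j$ such that
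\[
\int_{A_{r/2}(t)}e(\psi(t))\,dv^{g(t)}\leq C_j(\eta+t^j)\qquad\text{for all }t\in[0,T].
\]
\end{prop}

\begin{proof}
Put $\Psi=\nabla\psi$ and $u=1-|\psi|^2\in[0,1]$. Let $w\geq0$ be a compactly supported Lipschitz function with $\partial_tw\leq0$. From~\eqref{evol} and $\scal\geq-\kappa$ we get
\begin{align*}
\tfrac{d}{dt}\int w^2|\Psi|^2&\leq-2\int\langle\cD\Psi,\cD(w^2\Psi)\rangle-\tfrac12\int\scal\,w^2|\Psi|^2\\
&\leq\int\bigl(2|\nabla w|^2+\kappa w^2\bigr)|\Psi|^2,
\end{align*}
where we used $4w|\nabla w||\cD\Psi||\Psi|\leq2w^2|\cD\Psi|^2+2|\nabla w|^2|\Psi|^2$. In the same way~\eqref{length} gives
\begin{align}
\tfrac{d}{dt}\int w^2u^2&\leq\int\bigl(2|\nabla w|^2+\kappa w^2\bigr)u^2+4\int w^2|\Psi|^2,\notag\\
\tfrac{d}{dt}\int w^2|\psi|^2&\leq-\int w^2|\Psi|^2+\int\bigl(4|\nabla w|^2+\kappa w^2\bigr).\label{cacc}
\end{align}
Choose radii $r=s_0>s_1>\ldots>r/2$. Let $w_l=\zeta_l(d_t(x,\cdot)+\beta\sqrt t)$, where $\zeta_l$ is a non-increasing Lipschitz function equal to $1$ on $[0,s_{l+1}]$ and to $0$ on $[s_l,\infty)$. By~\eqref{dist1} we have $\partial_tw_l\leq0$ and $A_r(t)\subset B_0(x,r)$, so that $\vol_tA_r(t)\leq e^\kappa V$. Put $I_l(t)=\int_{A_{s_l}(t)}e(\psi(t))$. Integrating~\eqref{cacc} with $w=w_0$ gives $\int_0^TI_1\,dt\leq C$. The other two inequalities with $w=w_l$ give
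\[
I_{l+1}(t)\leq\eta+C_l\int_0^tI_l(t')\,dt'.
\]
Hence $I_2\leq\eta+C$, and $I_{j+2}(t)\leq C_j(\eta+t^j)$ by induction.
\end{proof}

\begin{cor}\label{pointwise}
For all $k\geq0$ and $j\geq1$ there are $C$ and $t_0>0$ with the following property. For every $t\in(0,\min\{t_0,T\}]$ there is $\eta_0>0$ such that $\eta\leq\eta_0$ implies
\[
1-|\psi|^2+|\nabla^{k+1}\psi|+|\nabla^k\Ric|\leq Ct^j\qquad\text{at }(x,t).
\]
\end{cor}

\begin{proof}
For small $t$ we have $B_t(x,\sqrt t)\subset A_{r/2}(t)$. On this ball we use the bounded geometry of $t^{-1}g(t)$ to interpolate between the $L^2$-bound of Proposition~\ref{decay} and the bounds~\eqref{bern} for derivatives of high order. This gives, for every $l$,
\[
1-|\psi|^2+\sum_{a=1}^{k+2}|\nabla^a\psi|\leq C_{k,l}\,t^{-m}(\eta+t^l)^{1/4}\qquad\text{at }(x,t),
\]
where $m$ depends only on $n$ and $k$. Take $l=4(m+j)$ and $\eta_0=t^l$. For small $t$ it follows that $|\psi|\geq\frac12$ at $(x,t)$. The left-hand side of~\eqref{ricid} is a contraction of $\nabla^2\psi$, and $|Y\cdot\psi|=|Y||\psi|$ for every vector $Y$. Differentiating~\eqref{ricid} up to $k$ times therefore bounds $\Ric,\ldots,\nabla^k\Ric$ in turn.
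\end{proof}

\section{Limits with almost parallel spinors}

We now prove Theorem~B. As we shall pass to tangent cones and to universal covers, we work with pointed limits.

\begin{defn}
A non-collapsed limit $X$ of spin manifolds $(M_i,g_i,p_i)$ is {\em spinorial} if there are smooth spinors $\phi_i$ on $M_i$ with $|\phi_i|\leq1$ and
\[
\int_{B(p_i,R)}e(\phi_i)\,dv^{g_i}\to0\qquad\text{for every }R>0.
\]
\end{defn}

Every tangent cone of a spinorial limit is a spinorial limit. Indeed, rescaling by a fixed factor changes these integrals by a bounded factor, so the claim follows by choosing a diagonal sequence.

\begin{thm}\label{main}
Let $X$ be a spinorial limit. Then $\cR$ is open and is a smooth Ricci-flat manifold, whose distance agrees locally with $d$. It has a spin structure with a parallel unit spinor. The set $\cS$ has Hausdorff dimension at most $n-4$.
\end{thm}

\subsection{Small Dirac spectrum}

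Theorem~B follows from Theorem~\ref{main} and the next lemma.

\begin{lem}\label{spectrum}
Let $(M_i,g_i)$ be complete spin manifolds with $\Ric\geq-\Lambda$ in which all unit balls have volume at least $v>0$. If $(*_{\epsilon_i})$ holds with $\epsilon_i\to0$, then there are points $p_i$ such that every limit of $(M_i,g_i,p_i)$ is spinorial.
\end{lem}

\begin{proof}
Let $(M,g)$ be one of these manifolds, with $\epsilon=\epsilon_i>0$. Fix $R\geq1$, and let $C$ denote constants depending on $n$, $\Lambda$ and $R$. There is a compactly supported smooth spinor $\zeta$ with $\int|D_g\zeta|^2<2\epsilon\int|\zeta|^2$. By~\eqref{weitz}, $\int|\nabla\zeta|^2<3\epsilon\int|\zeta|^2$. For $f\geq0$, Fubini's theorem and the Bishop--Gromov inequality show that
\[
C^{-1}\int_Mf\leq\int_M\Bigl(\frac1{\vol B(q,R)}\int_{B(q,R)}f\Bigr)dv(q)\leq C\int_Mf.
\]
Hence some ball $B=B(q,R)$ satisfies $\int_B|\nabla\zeta|^2<C\epsilon\int_B|\zeta|^2$. Normalise $\zeta$ so that $|\zeta|^2$ has mean value $1$ on $B$. Then $\int_B|\nabla\zeta|^2\leq C\epsilon$. Buser's Poincar\'e inequality~\cite{bu82}, applied to $|\zeta|$, gives $\int_B(1-|\zeta|)^2\leq C\epsilon$.

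The Lipschitz spinor $\phi=\zeta/\max\{1,|\zeta|\}$ satisfies $|\phi|\leq1$ and $e(\phi)\leq|\nabla\zeta|^2+4(1-|\zeta|)^2$. Mollifying in local unitary trivialisations, we obtain a smooth spinor with $|\phi|\leq1$ and $\int_Be(\phi)\leq C\epsilon$. Now let $R=R_i$ tend to infinity so slowly that $C\epsilon_i\to0$, and put $p_i=q$.
\end{proof}

\subsection{Local Ricci flows}\label{localflows}

We use two results. Say that a ball is {\em $\delta$-isoperimetric} if all smooth domains $\Omega$ in it satisfy $\vol(\partial\Omega)^n\geq(1-\delta)n^n\omega_n\vol(\Omega)^{n-1}$.

\smallskip

\noindent(P) {\em Pseudolocality} (\cite[10.1 and 10.2]{pe02}, see also~\cite{cty11},~\cite{kl08}). There are $\delta_0,\sigma,c>0$ depending on $n$ with the following property. Let $g(t)$ be a complete Ricci flow of bounded curvature. If $B_0(x,s)$ is $\delta_0$-isoperimetric and has $\scal\geq-s^{-2}$ at time zero, then $|\Rm|(x,t)\leq2/t$ and $\vol_tB_t(x,\sqrt t)\geq c\,t^{n/2}$ for $0<t\leq(\sigma s)^2$, as long as the flow is defined.

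\smallskip

\noindent(I) {\em Isoperimetry} (\cite{cm20}). There is $\delta=\delta(n)>0$ such that in a complete manifold, $\Ric\geq-\delta s^{-2}$ on $B(x,s)$ and $\vol B(x,s)\geq(1-3\delta)\omega_ns^n$ imply that $B(x,\delta s)$ is $\delta_0/2$-isoperimetric.

\smallskip

Fix this $\delta$. For a non-collapsed limit $X$ the set $X_\delta=\{\theta>1-\delta\}$ is open by (L1). If $W\subset X$ is bounded, open and connected and $0<r\leq1$, we denote by $W_i\subset M_i$ the union of the balls of radius $3r$ whose centres are within $a_i$ of $W$. Here $a_i\to0$ is chosen so that every point of $W$ is within $a_i$ of $M_i$. For large $i$ the set $W_i$ is connected.

The conformal completion in the next lemma is a device of Hochard~\cite{ho16}. It was combined with pseudolocality on Ricci limit spaces by Liu and Sz\'ekelyhidi~\cite{ls22}.

\begin{lem}\label{flows}
Let $W$ be open, connected and relatively compact in $X_\delta$. For small $r$ and large $i$ there are connected open sets $\overline W_i\subset U_i\subset M_i$ and controlled Ricci flows $g_i(t)$ on $U_i$, with $T$, $\kappa$, $c$ independent of $i$, such that
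\begin{equation}\label{initial}
g_i(0)\geq g_i\text{ on }U_i,\qquad g_i(0)=g_i\text{ on }W_i.
\end{equation}
\end{lem}

\begin{proof}
Choose $r$ such that the closed $6r$-neighbourhood of $W$ lies in $X_\delta$. By (L1), compactness and (I), there is $s_1>0$ such that for large $i$ every ball of radius $s_1$ in $M_i$ with centre within $5r$ of $W$ is $\delta_0/2$-isoperimetric. From a bounded number of the cut-off functions of~\cite[Theorem 6.33]{cc96} we obtain smooth functions $\chi_i:M_i\to[0,1]$. They are equal to $1$ on $W_i$, supported within $5r$ of $W$, and satisfy $|\nabla\chi_i|+|\Delta\chi_i|\leq C$ with $C$ independent of $i$.

Let $U_i$ be the component of $\{\chi_i>0\}$ containing $W_i$, and put $h_i=\chi_i^{-2}g_i$. This metric is complete, because $\chi_i$ is Lipschitz and vanishes on $\partial U_i$. It has bounded curvature for each $i$, because $\chi_i$ is smooth on the compact set $\overline U_i$. Further,
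\[
\scal^{h_i}=\chi_i^2\scal^{g_i}+2(n-1)\chi_i\Delta\chi_i-n(n-1)|\nabla\chi_i|^2\geq-\kappa
\]
with $\kappa$ independent of $i$. As $|d\log\chi_i|_{h_i}\leq C$, the ratio $\chi_i/\chi_i(x)$ lies between $e^{-Cs}$ and $e^{Cs}$ on the $h_i$-ball of radius $s$ about any $x\in U_i$. This ball is contained in the $g_i$-ball of radius $s$, and the isoperimetric inequality is scale invariant. Thus for some $s\leq\min\{s_1,\kappa^{-1/2}\}$ independent of $i$, all $h_i$-balls of radius $s$ are $\delta_0$-isoperimetric.

Let $g_i(t)$ be Shi's flow~\cite{sh89} starting at $h_i$. By (P) its curvature stays bounded up to the time $T=\min\{1,(\sigma s)^2\}$, so it exists on $[0,T]$. The bound $\scal\geq-\kappa$ is preserved by the maximum principle.
\end{proof}

\subsection{The regular set}

Let $X$ be a spinorial limit and $W\subset X$ bounded, open and connected. Suppose we are given controlled flows $(U_i,g_i(t))$ with uniform constants which satisfy~\eqref{initial}, and choose $x_i\to x\in W$. By Hamilton's compactness theorem~\cite{ha95}, a subsequence of $(U_i,g_i(t),x_i)$ converges for $t\in(0,T]$ to a complete Ricci flow $(N,g(t),x_\infty)$. Let $F_i$ be the corresponding embeddings of an exhaustion of $N$ into $U_i$. For every $t>0$,~\eqref{dist1} and~\eqref{initial} give
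\[
d^{g_i}(F_iy,F_iz)\leq d^{g_i(t)}(F_iy,F_iz)+\beta\sqrt t.
\]
So the maps $F_i:N\to M_i$ are asymptotically equicontinuous. A further subsequence converges locally uniformly to a continuous map $\pi:N\to X$ with
\begin{equation}\label{pi1}
d(\pi y,\pi z)\leq d_t(y,z)+\beta\sqrt t.
\end{equation}
Put $N'=\pi^{-1}(W)$.

\begin{prop}\label{regular}
In this situation the following holds.

\smallskip

\noindent{\rm(i)} As $t\to0$, the metrics $g(t)$ converge smoothly on $N'$ to a Ricci-flat metric $g_\infty$. The curvature tensors converge uniformly on $N'$.

\smallskip

\noindent{\rm(ii)} The map $\pi:(N',g_\infty)\to(W,d)$ is a homeomorphism and a local isometry.

\smallskip

\noindent{\rm(iii)} Every compact domain $\Omega\subset N'$ carries a $g_\infty$-parallel unit spinor, for a spin structure pulled back by infinitely many of the $F_i$.
\end{prop}

\begin{proof}
(i) Transport $\phi_i$ to the spinor bundle of $g_i(0)$ by the Bourguignon--Gauduchon isometry, and cut it off outside $\overline W_i$. Let $\psi_i(t)$ be the solution of the heat equation with this initial value. For $y\in N'$ and large $i$, the ball $B_0(F_iy,2r)$ lies in $W_i$. Its volume is bounded by Bishop's inequality, and the integral of $e(\psi_i(0))$ over it tends to zero. We apply Corollary~\ref{pointwise} at $F_iy$ for fixed $t$ and let $i\to\infty$. This gives
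\begin{equation}\label{flatorder}
|\nabla^k\Ric^{g(t)}|\leq C_{k,j}\,t^j\qquad\text{on }N'
\end{equation}
for all $k$ and $j$, at first for small $t$ and then for all $t$ by Shi's estimates. Bounds on all covariant derivatives of $\dot g=-2\Ric$ imply that $g(t)$ extends smoothly to $t=0$, see~\cite[Chapter 6]{ck04}. The limit is Ricci-flat by~\eqref{flatorder}. Finally, $|\partial_t\Rm|\leq C(|\nabla^2\Ric|+|\Rm||\Ric|)$ is uniformly bounded on $N'$.

\smallskip

(ii) Let $d_\infty$ be the length distance of $(N',g_\infty)$. Letting $t\to0$ in~\eqref{pi1} shows that $d(\pi y,\pi z)\leq d_\infty(y,z)$. Conversely, Lemma~\ref{distlem} gives for small $t$
\begin{equation}\label{pi2}
d_t(y,z)\leq C_0\bigl(d(\pi y,\pi z)+\sqrt t\bigr)\qquad\text{if }y,z\in N'\text{ and }d(\pi y,\pi z)<r.
\end{equation}
Fix $y\in N'$ and a small compact $g_\infty$-ball about $y$. If $d(\pi y,\pi z)$ is small enough, then by~\eqref{pi2} and (i) the point $z$ lies in this ball and $d_\infty(y,z)\leq C_0\,d(\pi y,\pi z)$. Thus $\pi$ is injective on $N'$, and its inverse is continuous.

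To see that $\pi(N')=W$, join $x$ to a given $w\in W$ by a finite chain of points of $W$ with steps smaller than $r/2$. If $w_i\in M_i$ tends to $w$, then Lemma~\ref{distlem} bounds $d^{g_i(t)}(x_i,w_i)$ for a fixed small $t>0$. Hence $w_i=F_iy_i$ for a bounded sequence $y_i$ in $N$, and $\pi$ maps any accumulation point to $w$. So $\pi:N'\to W$ is a homeomorphism.

Next let $A\subset N'$ be compact. By (L1),
\[
\vol_{g(t)}A=\lim_i\vol_{g_i(t)}F_i(A)\leq e^{\kappa t}\limsup_i\vol_{g_i}F_i(A)\leq e^{\kappa t}\cH^n(\pi A),
\]
whence $\vol_{g_\infty}A\leq\cH^n(\pi A)$. Fix $\lambda\in(0,1)$ and $y\in N'$. Suppose that points $a\neq b$ near $y$ satisfy $d_\infty(a,b)\geq(1+2\lambda)s$, where $s=d(\pi a,\pi b)$. Then the $g_\infty$-balls $B(a,(1+\lambda)s)$ and $B(b,\lambda s)$ are disjoint, and $\pi$ maps both into $B(\pi a,(1+\lambda)s)$. Bishop's inequality on $X$ yields
\[
(1+\lambda)^n+\lambda^n\leq(1+o(1))(1+\lambda)^n\qquad\text{as }s\to0.
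\]
This is impossible for $a$ and $b$ close enough to $y$. Therefore $\pi^{-1}$ is locally $(1+2\lambda)$-Lipschitz for every $\lambda$. Hence $\pi$ preserves the length of curves, and it is a local isometry because $X$ is a length space.

\smallskip

(iii) Enlarge $\Omega$ slightly. By (i) and Corollary~\ref{pointwise} we can choose $t_l\to0$ and $i_l\to\infty$ such that on $\Omega$ the metrics $F_{i_l}^*g_{i_l}(t_l)$ converge smoothly to $g_\infty$, while the pull-backs $\psi^l$ of $\psi_{i_l}(t_l)$ satisfy $|\psi^l|\to1$ and $|\nabla\psi^l|\to0$ uniformly. There are only finitely many orientations and spin structures on $\Omega$, so we may assume that the pulled back ones all agree. Transport $\psi^l$ to the spinor bundle of $g_\infty$. By the Arzel\`a--Ascoli theorem a subsequence converges to a parallel unit spinor.
\end{proof}

\begin{cor}\label{regset}
If $X$ is a spinorial limit, then $\cR=X_\delta$. This set is a smooth Ricci-flat manifold with a spin structure and a parallel unit spinor.
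\end{cor}

\begin{proof}
By Lemma~\ref{flows} and Proposition~\ref{regular}, $X_\delta$ is locally isometric to smooth Ricci-flat manifolds. The smooth structures agree on overlaps, since isometries are smooth. In particular $X_\delta\subset\cR$, and the reverse inclusion is trivial. Exhaust each component of $\cR$ by compact domains. Each of these has a parallel unit spinor, has finitely many spin structures, and has a finite-dimensional space of parallel spinors for each of them. A diagonal argument gives a spin structure and a parallel unit spinor on the whole component.
\end{proof}

\subsection{The singular set}

\begin{lem}\label{lowcodim}
Let $Z=\R^{n-k}\times C(Y)$ be a spinorial limit with $k\leq3$. Then $Z=\R^n$.
\end{lem}

\begin{proof}
For $k\leq1$ this follows from (L3). Let $k=2$ or $3$ and argue by induction. At a point off the axis $\R^{n-k}\times\{0\}$, every tangent cone is a spinorial limit which splits off $\R^{n-k+1}$. Hence such a point is regular. By Corollary~\ref{regset}, the complement of the axis is smooth and Ricci-flat and has a parallel unit spinor. Translations and dilations act on it by homotheties, hence smoothly. So $Y$ is a closed Riemannian manifold of dimension $k-1$. Let $Y_0$ be one of its components.

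If $k=2$, then $Y_0$ is a circle, say of length $\ell>0$. The holonomy around the axis is the rotation of a $2$-plane by the angle $\ell$, up to sign. The two lifts of this rotation to the spin group act on spinors with eigenvalues $\pm e^{\pm i\ell/2}$. One of these lifts fixes a non-zero spinor, so $\ell\in2\pi\mathbb Z$.

If $k=3$, then $Y_0$ has Gauss curvature $1$ because its cone is Ricci-flat. It is orientable because the regular set is spin. Thus $Y_0$ is the unit sphere.

In both cases the density of $Z$ at the vertex is at least $1$. By (L1) and (L2), $Z=\R^n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemma~\ref{lowcodim}, no tangent cone at a point of $\cS$ splits off $\R^{n-3}$. So $\cS$ has dimension at most $n-4$ by (L3). The remaining assertions are Corollary~\ref{regset}.
\end{proof}

\section{Lower bounds on the sectional curvature}

In this section we prove Theorem~C. The additional ingredient is a theorem of Kapovitch~\cite{ka02}: if $X$ is a non-collapsed limit of compact manifolds with a uniform lower bound on the sectional curvature, then all iterated spaces of directions of $X$ are homeomorphic to spheres.

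\begin{prop}\label{smooth}
In the situation of Theorem~B, assume in addition a uniform lower bound on the sectional curvature. Then $\cS$ is empty. For infinitely many $i$ there is a diffeomorphism $X\to M_i$ such that the pulled back spin structure has a parallel unit spinor.
\end{prop}

\begin{proof}
Suppose that $\cS\neq\emptyset$. Among the iterated spaces of directions of $X$ which are not isometric to a unit sphere, let $Y$ be one of least dimension $k-1$. Then $Z=\R^{n-k}\times C(Y)$ is an iterated tangent cone of $X$, and thus a spinorial limit. By Lemma~\ref{lowcodim}, $k\geq4$. By the choice of $Y$, all points of $Z$ off the axis are regular. As in the proof of Lemma~\ref{lowcodim}, $Y$ is a smooth closed manifold and its cone is Ricci-flat away from the vertex.

Now $Z$ has non-negative curvature in the sense of Alexandrov. Its smooth part therefore has $\sec\geq0$ and $\Ric=0$, so it is flat. Hence $Y$ has constant curvature $1$. By Kapovitch's theorem $Y$ is simply connected, so it is the unit sphere. This is a contradiction.

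We may now apply Lemma~\ref{flows} and Proposition~\ref{regular} with $W=X$. Then $N=N'$ is compact and isometric to $X$, so the embeddings $F_i:N\to M_i$ are diffeomorphisms for large $i$. The last claim is Proposition~\ref{regular}(iii) with $\Omega=N$.
\end{proof}

\begin{proof}[Proof of Theorem~C]
If (i) fails, there is a convergent sequence of counterexamples with $\epsilon_i\to0$. This contradicts Proposition~\ref{smooth}.

If the first assertion of (ii) fails, there is a convergent sequence with $\sec\geq-\epsilon_i\to0$ and $\ker D_{g_i}\neq0$ such that no $M_i$ admits a flat metric. By Proposition~\ref{smooth} the limit is a smooth Ricci-flat manifold diffeomorphic to infinitely many $M_i$. It has $\sec\geq0$, so it is flat, which is a contradiction. Finally, $\hat A(M)$ vanishes by the index theorem if $D_g$ is invertible, and by Chern--Weil theory if $M$ is flat.
\end{proof}

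\section{Aspherical manifolds}

Finally we prove Theorem~D. Let $(M_i,g_i)$ be a sequence satisfying its hypotheses with $\epsilon_i\to0$. It suffices to show that the conclusion holds along a subsequence.

The universal covers $\tilde M_i$ are contractible, hence spin, and satisfy $(*_{\epsilon_i})$. By a theorem of Guth~\cite{gu11}, for each $R>0$ the universal cover of a compact aspherical $n$-manifold contains a ball of radius $R$ and volume at least $c_nR^n$, where $c_n>0$. Since $\diam M_i\leq1$, we obtain
\begin{equation}\label{guth}
\vol B(q,R+1)\geq c_nR^n\qquad\text{for all }q\in\tilde M_i\text{ and }R>0.
\end{equation}
By the Bishop--Gromov inequality, Lemma~\ref{spectrum} applies to $\tilde M_i$. After passing to a subsequence, $(\tilde M_i,p_i,\pi_1(M_i))$ converges equivariantly~\cite{fy92} to a triple $(X,p,G)$. Here $X$ is a spinorial limit, $G$ is a closed cocompact group of isometries, and $M_i$ converges to $X/G$.

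\subsection{The limit of the universal covers}

\begin{prop}\label{euclid}
The space $X$ is isometric to $\R^n$.
\end{prop}

\begin{proof}
As a Ricci limit, $(X,d,\cH^n)$ is an $\mathrm{RCD}(-\Lambda,n)$ space. We first show that it is $\mathrm{RCD}(0,n)$. Let $f$ be a test function, that is, $f$ is bounded and Lipschitz and $f,\Delta f\in W^{1,2}$. By Savar\'e~\cite{sa14},
\[
\Gamma_2(f)=\tfrac12\Delta|\nabla f|^2-\langle\nabla f,\nabla\Delta f\rangle\,\cH^n
\]
is a measure, and $\Gamma_2(f)\geq-\Lambda|\nabla f|^2\cH^n$. In particular, its restriction to the null set $\cS$ is non-negative. On the smooth Ricci-flat manifold $\cR$ we have $f\in W^{3,2}_{loc}$, and Bochner's formula gives $\Gamma_2(f)=|\nabla^2f|^2\cH^n$ there. Thus $\Gamma_2(f)\geq\frac1n(\Delta f)^2\cH^n$ on all of $X$. By~\cite{eks15} and~\cite{ams19}, this Bochner inequality implies that $X$ is $\mathrm{RCD}(0,n)$.

We now follow the argument of Cheeger and Gromoll. By Gigli's splitting theorem~\cite{gi13}, $X=\R^k\times K$ as a metric measure space, where $K$ contains no line. Isometries of $X$ preserve this splitting, so the isometry group of $K$ is cocompact. If $K$ were non-compact, it would therefore contain a line. Hence $K$ is compact, and balls of radius $R\geq1$ in $X$ have volume at most $CR^k$. By~\eqref{guth} and (L1) we have $k=n$. Since $X$ has dimension $n$, the factor $K$ is a point.
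\end{proof}

Thus $M_i$ converges to $\R^n/G$. If the $M_i$ are tori, then $G$ is abelian. For $\gamma\in G$, the points of minimal displacement form a non-empty affine subspace which is invariant under $G$. By cocompactness it is all of $\R^n$, so $\gamma$ is a translation. Hence $\R^n/G$ is a flat torus.

\subsection{Almost flat metrics}

It remains to show that $M_i$ is infranil for large $i$. Every point of $\tilde M_i$ can be moved to within distance $1$ of $p_i$ by a deck transformation. By Proposition~\ref{euclid}, (L1) and (I), there is therefore $s>0$ such that for large $i$ all balls of radius $s$ in $\tilde M_i$ are $\delta_0$-isoperimetric. We apply (P) to the lift of the Ricci flow of $(M_i,g_i)$. It follows that this flow exists on an interval $[0,T]$ independent of $i$, and that its lift $g_i(t)$ is controlled with uniform constants.

By Lemma~\ref{distlem} with $r=1$, there is $L$ such that for all small $t$ the $g_i$-ball of radius $1$ about $p_i$ lies in the closed $g_i(t)$-ball of radius $L$ about $p_i$. The latter thus projects onto $M_i$, and $\diam(M_i,g_i(t))\leq2L$.

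We apply Proposition~\ref{regular} with $U_i=\tilde M_i$, $x_i=p_i$ and $W=B(p,L+2)\subset\R^n$. By~\eqref{pi1}, the ball $B_t(x_\infty,L+1)$ lies in $N'$ for small $t$. The metric $g_\infty$ is flat, so $\sup_{N'}|\Rm^{g(t)}|\to0$ as $t\to0$. Choosing first $t$ small and then $i$ large, we can make
\[
\sup_{M_i}|\Rm^{g_i(t)}|\cdot\diam(M_i,g_i(t))^2
\]
as small as we wish. By the theorem of Gromov and Ruh on almost flat manifolds~\cite{gr78},~\cite{ru82}, $M_i$ is diffeomorphic to an infranilmanifold for large $i$. This proves Theorem~D.

\end{document}
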